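\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\uHom}{\underline{\Hom}}
\newcommand{\Pic}{\mathcal{P}ic}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
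\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ra}{\rightarrow}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\DD{\mathbb D}\def\GG{\mathbb G}
\def\NN{\mathbb N}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\VV{\mathbb V}
\def\WW{\mathbb W}\def\ZZ{\mathbb Z}\def\fS{\mathfrak S}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cR{\mathcal R}

\title[The motive of the stack of bundles on a family of curves]{A formula for the Voevodsky motive of the moduli stack of bundles on an arbitrary family of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the relative motive, with rational coefficients, of the stack of torsors under any reductive group scheme on any flat proper family of curves, with no restriction on the singularities. We also treat simply connected groups with arbitrary bad reduction, which lifts the Atiyah--Bott formula of Gaitsgory and Lurie to motives.
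\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a scheme or an algebraic stack, locally of finite type over a field or over $\ZZ$. Let $p:C\ra S$ be a \emph{family of curves}: a flat proper morphism with fibres of dimension at most one which, smooth-locally on $S$, is a morphism of schemes. The fibres may be singular, reducible or non-reduced, and $p$ need not have a section. For a group scheme $G$ over $C$, let $\Bun_G\ra S$ be the stack of $G$-torsors. Our main result describes its relative motive in $\DM(S):=\DM(S,\QQ)$.

\begin{thm}\label{main thm}
For every family of curves $p:C\ra S$ and every reductive group scheme $G$ over $C$, the characteristic classes of the universal torsor induce an isomorphism
\[ M_S(\Bun_G)\simeq M_S(\Bun_G^{\ab})\otimes \Sym^*(p_*\VV_G). \]
\end{thm}

Here $\Sym^*:=\bigoplus_{r\geq 0}\Sym^r$, and $\VV_G$ is an Artin--Tate motive on $C$ defined in \S\ref{sec taut}. If $G$ is split and its root system has fundamental degrees $d_1,\dots,d_l$, then $\VV_G=\bigoplus_i\QQ\{d_i\}$, where $\QQ\{i\}:=\QQ(i)[2i]$. If the derived group $G^{\mathrm{der}}$ is simply connected, then $\Bun_G^{\ab}$ is the stack of torsors under the torus $G/G^{\mathrm{der}}$; the general definition is in \S\ref{sec reductive}. For $G=\GL_n$ we obtain the following.

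\begin{cor}\label{cor vb}
The stack $\Bun_n$ of rank $n$ vector bundles on any family of curves satisfies
\[ M_S(\Bun_n)\simeq M_S(\Pic)\otimes\bigotimes_{i=2}^n\Sym^*(p_*\QQ\{i\}), \]
where $\Pic=\Bun_1$. In particular, let $C$ be a smooth projective geometrically connected curve over a field, with or without a rational point, and put $Z(C,\QQ\{i\}):=\bigoplus_{j\geq0}M(C^{(j)})\{ij\}$. Then
\begin{equation}\label{eq HPL}
M(\Bun_{n,d})\simeq M(\Jac(C))\otimes M(B\GG_m)\otimes\bigotimes_{i=1}^{n-1}Z(C,\QQ\{i\}).
\end{equation}
\end{cor}

These results apply, for example, to the universal curve over $\overline{\mathcal M}_{g}$ over $\ZZ$. They also compute rational Chow groups. If $S$ is a smooth connected variety of dimension $s$ and $G$ is split, semisimple and simply connected, then applying $\Hom(-,\QQ\{j\})$ gives
\[ \CH^j(\Bun_G)\simeq\bigoplus_{m\in\NN^l}\CH_{s-j+\sum d_im_i}\bigl(C^{m_1+\dots+m_l}\bigr)^{\fS_{m_1}\times\dots\times\fS_{m_l}}, \]
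where the possibly singular fibre powers of $C$ are taken over $S$.

\subsection{Overview of previous results}

Formula \eqref{eq HPL} was conjectured by Hoskins and Pepin Lehalleur in \cite{HPL1}, and they proved it for curves with a rational point in \cite[Theorem 1.1]{HPL2}. Their proof approximates $\Bun_{n,d}$ by smooth Quot schemes and uses small maps from Flag-Quot schemes, so it is tied to smooth curves and to vector bundles. They later treated coherent sheaves \cite{HPL4} and, in an appendix to \cite{HPL3}, bundles with fixed determinant, allowing families of smooth curves. Ghosh and Saha \cite{GS} decompose the relative Chow motive of the moduli space of stable bundles of rank two and odd degree on a smooth complex family. A formula in the Grothendieck ring for split groups on smooth curves was conjectured by Behrend and Dhillon \cite{BD}.

For constant groups on smooth curves, the cohomology of $\Bun_G$ was computed by Atiyah and Bott \cite{AB} and by Heinloth and Schmitt \cite{HS}. The cohomological result closest to ours is due to Gaitsgory and Lurie \cite{GL,Ga2} (see also \cite{Ho}). They determine the $\ell$-adic cohomology of $\Bun_G$ for a smooth curve over an algebraically closed field and a smooth affine $G$ with connected fibres and semisimple simply connected generic fibre. For the cohomology of the stack of line bundles on a nodal curve of compact type, see \cite{CN}. None of these results is used in our proofs.

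\subsection{Summary of the results and methods}

From now on, simply connected groups are understood to be semisimple. We deduce Theorem \ref{main thm} from a statement with level structures, in which the group is allowed to degenerate. For a closed subscheme $Z\subset C$ which is finite and flat over $S$, possibly empty, let $\Bun_{G,Z}$ be the stack of $G$-torsors trivialised along $Z$, and let $p_U:U=C\smallsetminus Z\ra S$ be the projection.

\begin{thm}\label{thm level}
Let $G$ be a smooth affine group scheme over a family of curves $C\ra S$, and suppose that $G$ is simply connected over $U$. Then
\[ M_S(\Bun_{G,Z})\simeq\Sym^*(p_{U!}\VV_G). \]
\end{thm}

No further condition is imposed along $Z$; in particular, wild ramification is allowed. For a smooth curve over a field, this is the motivic form of the Atiyah--Bott formula of \cite{Ga2}. Proposition \ref{prop log} removes the level structure in general. For parahoric group schemes one obtains an explicit pure motive.

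\begin{thm}\label{thm parahoric}
Let $C$ be a smooth connected projective curve over an algebraically closed field. Let $G$ be a smooth affine group scheme over $C$ with connected fibres, which is simply connected outside a finite set $Z$. Suppose that for $x\in Z$ the rank of the fibre $G_x$ equals the split rank of $G$ over the local field at $x$, as is the case when $G$ is parahoric. Then
\[ M(\Bun_G)\simeq\Sym^*\Bigl(\bigoplus_d\bigl(M(\widetilde C)\otimes V_d\bigr)^\Gamma\{d-1\}\Bigr)\otimes\bigotimes_{x\in Z}L_x. \]
Here $\Gamma$, $V_d$ and the $\Gamma$-cover $\widetilde U\ra U$ are as in \S\ref{sec taut}, and $\widetilde C$ is the smooth compactification of $\widetilde U$. If $I_x\subset\Gamma$ is an inertia group at $x$, then $L_x=\bigoplus_j\QQ\{j\}^{\oplus b_j}$ is the finite sum determined by
\[ \sum_jb_jt^j=\prod_d(1-t^d)^{\dim V_d^{I_x}}\cdot\sum_j\dim\CH^j(BG_x)\,t^j. \]
\end{thm}

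In \S\ref{sec classes} we construct the map in Theorem \ref{thm level} over $S$, compatibly with base change. As in the work of Ancona, Huber and Pepin Lehalleur on commutative group schemes \cite{AHPL}, it then suffices to study geometric fibres. There, an Eilenberg--Moore argument (Theorem \ref{thm torsor}) shows that the validity of the formula does not depend on $Z$. Once $Z$ is large enough, a singular curve may be replaced by its normalisation.

For a smooth curve we compare $\Bun_{G,Z}$ with Beilinson--Drinfeld Grassmannians, whose motives we compute in \S\ref{sec Gr}. This idea is the non-abelian Poincar\'e duality of Gaitsgory and Lurie \cite{Ga1,GL}, and we use generic trivialisations in the manner of Barlev \cite{Bar}. In \S\ref{sec system} we replace the Ran space by an increasing sequence of affine spaces of divisors, so that no Verdier duality on the Ran space is needed. The proofs are completed in the rest of \S\ref{sec formula}.

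The integral analogue of Theorem \ref{main thm} is false. Indeed, for $C=\PP^1_\CC$ the stack $BG_2$ is a retract of $\Bun_{G_2}$ and has $2$-torsion in its cohomology, while the symmetric powers of $C$ have none. We do not decide whether Corollary \ref{cor vb} has an integral refinement for singular curves.

\subsection{Background on motives}

We take $\DM(S)$ to be the stable $\infty$-category of \'etale motives with rational coefficients, extended to stacks by descent \cite[Appendix A]{Kha}. Limits, colimits, algebras and modules are meant in the $\infty$-categorical sense, and Chow groups have rational coefficients. Besides the six operations, with base change, purity and localisation \cite{Ayo,CD}, we use the following standard facts.

\begin{enumerate}[label={\upshape(M\arabic*)}]
\item\label{M1} If $S$ is a separated scheme of finite type over a field or over $\ZZ$, then $\DM(S)$ is compactly generated by the twists of the motives of smooth affine $S$-schemes. The six operations preserve compact objects, so $f^!$ commutes with sums as well as products. Finite universal homeomorphisms induce equivalences. Over a field, compact objects are dualisable.
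\item\label{M2} A morphism in $\DM(S)$ is an isomorphism if its pullback to every geometric point is one \cite[Lemma A.6]{AHPL}.
\item\label{M3} The functor $M_S$ extends to presheaves of spaces on smooth $S$-schemes. The extension preserves colimits, satisfies the K\"unneth formula and factors through \'etale sheafification. The motive of a smooth stack is thus computed by the \v Cech nerve of an atlas, and it commutes with base change. Over a field $k$, the functor $M$ extends in the same way to presheaves on all affine $k$-schemes of finite type, with the same value on smooth stacks.
\item\label{M4} For a smooth variety $T$ and a smooth stack $X$ over a perfect field, we have $\Hom(M(T),M(X)(j)[i])=0$ for $i>j+\dim T$, because $M(X)$ is connective for the homotopy t-structure.
\end{enumerate}

We write $K^\vee=\uHom(K,\QQ)$ and regard $\Sym^rK$ as the direct summand $(K^{\otimes r})^{\fS_r}$ of $K^{\otimes r}$. The free commutative algebra on $K$ is $\Sym^*K$. For $K\in\DM(S)$ and a scheme $Y$ over $S$, we put $K(Y):=\Map_{\DM(Y)}(\QQ,K|_Y)$. If $S=\Spec k$ and $K$ is compact, this equals $\Map(M(Y),K)$ for $Y$ of finite type.

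\section{Characteristic classes and induced maps on motives}\label{sec classes}

\subsection{Construction of the tautological map}\label{sec taut}

Let $Z\subset C$ be finite and flat over $S$, with complement $j:U\ra C$. Let $G$ be a smooth affine group scheme over $C$ which is reductive over $U$. The stack $\Bun_G$ is algebraic and locally of finite type over $S$, with affine diagonal \cite{HR}. It is smooth over $S$ because coherent $H^2$ vanishes on curves. The map $\Bun_{G,Z}\ra\Bun_G$ is a torsor under the smooth affine group $\Res_{Z/S}G$.

We work on one connected component of $U$ at a time. Let $G_0$ be the pinned split simply connected group over $\ZZ$ with the same root system as $G$, and write $\Aut(G_0)=G_0^{\ad}\rtimes\Gamma$. Let $X^*$ be the weight lattice and $R\subset\Sym^*(X^*_\QQ)$ the ring of Weyl group invariants. Choose a $\Gamma$-stable graded subspace $V^\vee=\bigoplus_{d\geq2}V_d^\vee$ which freely generates $R$. The adjoint group of $G|_U$ is classified by a map $U\ra B\Aut(G_0)$, which induces a $\Gamma$-torsor $\varpi:\widetilde U\ra U$. We define
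\[ \VV=\VV_G:=\bigoplus_d(\varpi_*\QQ\otimes V_d)^\Gamma\{d\}\in\DM(U),\qquad N:=p_{U!}\VV\in\DM(S). \]
Up to duality, twists and shifts, $\VV$ is Gross's motive \cite{Gro} of the derived group. It is unchanged by inner twisting.

The space $R_d$ is spanned by sums of $d$th powers of weights over Weyl orbits, and hence by Chern character components of representations of $G_0^{\ad}$ over $\ZZ$. Lifting the inclusion $V^\vee\subset R$ in this way and averaging over $\Gamma$, we obtain a class
\[ \xi\in\bigoplus_d\bigl(H^{2d}(BG_{0,\ZZ}^{\ad},\QQ(d))\otimes V_d\bigr)^\Gamma. \]
By \'etale descent, $\xi$ is a class on $B\Aut(G_0)$ with twisted coefficients. Pull it back along the map $BG|_U\ra B\Aut(G_0)$ which sends a torsor $\cP$ to the inner twist ${}^{\cP}G^{\ad}$. Restricting to the second summand of $M_U(BG)=\QQ\oplus\overline M_U(BG)$ gives
\[ c:\overline M_U(BG)\ra\VV. \]
Wherever $G$ is identified with $G_0$, the class $c$ is pulled back from $BG_{0,\ZZ}$. Over a field its components freely generate $\CH^*(BG_0)=R$ (see \cite[Proposition 6]{EG}).

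An \emph{extension} of $c$ is a motive $\cF\in\DM(C)$ with a morphism $\overline M_C(BG)\ra\cF$ whose restriction to $U$ is identified with $c$. By adjunction, $j_*\VV$ is an extension, and every other extension maps to it. An extension gives pointed maps $BG(Y)\ra\cF(Y)$, natural in the $C$-scheme $Y$. For an $S$-scheme $T$ we obtain a natural map of fibre sequences
\begin{equation}\label{eq fib}
\vcenter{\xymatrix{
\Bun_{G,Z}(T)\ar[r]\ar[d]&BG(C_T)\ar[r]\ar[d]&BG(Z_T)\ar[d]\\
N(T)\ar[r]&\cF(C_T)\ar[r]&\cF(Z_T),
}}
\end{equation}
where the lower row comes from localisation and proper base change. The left arrow does not depend on the extension, and it defines
\[ \theta:M_S(\Bun_{G,Z})\ra N. \]
This map is compatible with base change in $S$, with enlarging $Z$, and with pulling back $G$ and $Z$ along a finite morphism of curves over a field.

\begin{lemma}\label{lem vanishing}
\begin{enumerate}[label={\upshape(\roman*)}]
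\item If $Y$ is separated and of finite type over a field or over $\ZZ$, then $H^i(Y,\QQ(n))=0$ for $i>n+\dim Y$.
\item Suppose that $S$ is affine, $C$ is a scheme and $P\in\DM(S)$ is compact. Then $\Hom(P,N^{\otimes r}\{e\})=0$ for all $r,e\geq0$ with $r+e$ sufficiently large.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For regular $Y$ the group is $K_{2n-i}(Y)^{(n)}_\QQ$, and this is Soul\'e's bound \cite{Sou}. In general we use induction on the dimension. By descent for closed covers, we may assume that $Y$ is integral. By \cite{dJ}, there is an alteration $Y'\ra Y$ with $Y'$ regular and a finite group $\Pi$ acting on $Y'$ over $Y$, such that $Y'/\Pi\ra Y$ is generically radicial. For a large enough nowhere dense closed subset $D\subset Y$, with preimage $D'$, proper base change and localisation give exact sequences
\[ H^{i-1}(D',\QQ(n))^\Pi\ra H^i(Y,\QQ(n))\ra H^i(Y',\QQ(n))^\Pi\oplus H^i(D,\QQ(n)). \]
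The outer terms vanish for $i>n+\dim Y$.

(ii) We may take $P=M_S(T)(a)[b]$. Embed $\widetilde U$ as an open subscheme of a finite $C$-scheme $\widetilde C$. Put $Y=T\times_S\widetilde C^r$ and $\partial Y=Y\smallsetminus(T\times_S\widetilde U^r)$. Our group is a summand of a finite sum of groups $H^{2w-b}(Y,\partial Y;\QQ(w-a))$ with $w\geq2r+e$. Since $\dim Y\leq\dim T+r$, these vanish by (i) once $r+e>\dim T+1+b-a$.
\end{proof}

Smooth pullbacks commute with sums and products. The lemma therefore shows, for any $S$, that $\Sym^*N\ra\prod_r\Sym^rN$ is an isomorphism.

\begin{defn}
For a morphism $\eta:M_S(X)\ra N$, let $\exp(\eta):M_S(X)\ra\Sym^*N$ be the map whose $r$th component is the composite of the diagonal $M_S(X)\ra M_S(X)^{\otimes r}$ with $\eta^{\otimes r}$. We call $\exp(\theta)$ the \emph{tautological map}.
\end{defn}

Since $\exp(\eta)$ is determined by its components, it commutes with base change when $X$ is a smooth stack. Given $\eta_i:M_S(X_i)\ra N_i$ for $i=1,2$, the exponential of the induced map $M_S(X_1\times_SX_2)\ra N_1\oplus N_2$ is identified with $\exp(\eta_1)\otimes\exp(\eta_2)$.

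\subsection{Motives of torsors under connected groups}

In this subsection $S=\Spec k$, with $k$ algebraically closed. For a smooth stack $X$, the dual $h(X):=M(X)^\vee$ is a commutative algebra, and $M(X)$ is an $h(X)$-module by cap product.

\begin{defn}
A morphism of commutative algebras $A\ra h(X)$ \emph{presents} $X$ if its transpose $M(X)\ra A^\vee$ is an isomorphism. A motive $K$ is \emph{bounded} if, for each compact $P$, we have $\Hom(P,K\{e\})=0$ for $e\gg0$.
\end{defn}

The transpose is $A$-linear: it corresponds to the counit $M(X)\ra\QQ$ under the coinduction adjunction. The tautological map is an isomorphism if and only if the algebra map $\Sym^*(N^\vee)\ra h(\Bun_{G,Z})$ induced by $\theta^\vee$ presents $\Bun_{G,Z}$. Bounded motives are stable under twists, shifts and cones. They include $M(X)$ by \ref{M4}, and $\Sym^*N$ by Lemma \ref{lem vanishing}.

Let $H$ be a smooth connected affine $k$-group and put $B:=h(BH)$. Its unipotent radical does not affect $M(BH)$. By the splitting principle, $M(BH)$ is a summand of the motive of the classifying stack of a maximal torus. Hence $M(BH)=\bigoplus_n\CH^n(BH)^\vee\{n\}$. The ring $\CH^*(BH)$ is a ring of Weyl group invariants, so it is polynomial on generators $x_1,\dots,x_l$ of degrees $e_i\geq1$. All these sums of Tate motives are also products, as one sees by mapping in from compact objects. It follows that
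\begin{equation}\label{eq BH}
B\simeq\Sym^*\Bigl(\bigoplus_i\QQ\{-e_i\}\Bigr)\qquad\text{and}\qquad M(BH)\simeq B^\vee.
\end{equation}

\begin{thm}\label{thm torsor}
Let $X'\ra X$ be an $H$-torsor of smooth stacks, and let $B\ra A\ra h(X)$ be a factorisation of the pullback map through a commutative algebra $A$ with $A^\vee$ bounded. Then $A$ presents $X$ if and only if $A':=A\otimes_B\QQ$ presents $X'$.
\end{thm}
\begin{proof}
For a $B$-module $K$, put $K_0=K$ and let $K_i$ be the fibre of $x_i:K_{i-1}\ra K_{i-1}\{e_i\}$. By \eqref{eq BH} we have $K_l=\uHom_B(\QQ,K)$. In particular, this functor of $K$ preserves colimits.

For a presheaf $Y$ over $BH$, put $Y'=Y\times_{BH}\Spec k$. As $B$ acts on $M(Y')$ through $\QQ$, there is a natural map
\begin{equation}\label{eq EM}
M(Y')\ra\uHom_B(\QQ,M(Y)).
\end{equation}
We claim that its cone $Q(Y)$ is zero. The functor $Q$ preserves colimits and satisfies \'etale descent. If $Y\ra BH$ factors through $\Spec k$, then $Q(Y)=M(Y)\otimes Q_0$, where $Q_0:=Q(\Spec k)$. It is therefore enough to show that $Q_0=0$. We know that $Q(BH)=0$, since $\uHom_B(\QQ,B^\vee)=\QQ$.

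By the Bruhat decomposition and the Gysin triangles, the reduced motive of $H$ is a finite extension of shifts of motives $\QQ(n)$ with $n\geq1$. In particular, $Q_0$ is a compact mixed Tate motive. If $Q_0\neq0$, there is a least $n$ with $R\!\Hom(Q_0,\QQ(n))\neq0$. For this $n$, the unit of $H$ induces isomorphisms
\[ R\!\Hom(M(H^m)\otimes Q_0,\QQ(n))\simeq R\!\Hom(Q_0,\QQ(n))\qquad(m\geq0). \]
Thus $R\!\Hom(Q(-),\QQ(n))$ is constant on the \v Cech nerve $H^\bullet$ of $\Spec k\ra BH$. It follows that $R\!\Hom(Q(BH),\QQ(n))\neq0$. This contradiction proves the claim.

Let $K$ be the cone of $M(X)\ra A^\vee$. By \eqref{eq EM} and the identity $\uHom_B(\QQ,A^\vee)=A'^\vee$, the cone of $M(X')\ra A'^\vee$ is $K_l$. So $K=0$ implies $K_l=0$. Conversely, all the $K_i$ are bounded. If $K_i=0$, then $K_{i-1}\simeq K_{i-1}\{me_i\}$ for every $m\geq0$, and boundedness forces $K_{i-1}=0$. Hence $K_l=0$ implies $K=0$.
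\end{proof}

\begin{cor}\label{cor change level}
Let $Z\subset Z'$ be finite subschemes of a proper $k$-scheme $C$ of dimension at most one, and suppose that $G$ is simply connected outside $Z$. Then the tautological map for $\Bun_{G,Z}$ is an isomorphism if and only if the one for $\Bun_{G,Z'}$ is.
\end{cor}
\begin{proof}
The map $\Bun_{G,Z'}\ra\Bun_{G,Z}$ is a torsor under $H=\ker(\Res_{Z'/k}G\ra\Res_{Z/k}G)$. This group is an extension of $\prod_{x\in Z'\smallsetminus Z}G_x$ by a split unipotent group. In diagram \eqref{eq fib} for $Z'$, replace the middle and right columns by their fibres over $BG(Z_T)\ra\cF(Z_T)$. This gives a map from the fibre sequence $\Bun_{G,Z'}\ra\Bun_{G,Z}\ra BH$ to the fibre sequence
\[ N'\ra N\ra N'':=\bigoplus_{x\in Z'\smallsetminus Z}x^*\VV, \]
where $N'$ is the motive attached to $Z'$. By the choice of $c$, the induced map $\Sym^*(N''^\vee)\ra B$ is an isomorphism. The free algebra functor preserves pushouts. So for $A=\Sym^*(N^\vee)$ we get $A'=\Sym^*(N'^\vee)$, with its tautological map to $h(\Bun_{G,Z'})$. Now apply Theorem \ref{thm torsor}.
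\end{proof}

\section{Motives of Beilinson--Drinfeld Grassmannians}\label{sec Gr}

In this section $C$ is a smooth connected projective curve over an algebraically closed field $k$, the divisor $Z$ is non-empty, and $G$ is simply connected over the affine curve $U$.

\subsection{Definitions and basic properties}

For a separated $k$-scheme $X$ of finite type with structure map $\pi_X$, we write
\[ \omega_X=\pi_X^!\QQ,\qquad\DD=\uHom(-,\omega_X),\qquad M(X;\cE)=\pi_{X!}(\omega_X\otimes\cE). \]
Put $\WW:=\VV\{-1\}$. By purity, $N^{\otimes r}=M(U^r;\WW^{\boxtimes r})$ and $N^\vee=p_{U*}\WW^\vee$.

\begin{defn}
Let $T$ be an affine $k$-scheme of finite type and $Y\subset C_T$ a relative effective Cartier divisor contained in $U_T$. We let $\Gr_Y$ be the functor sending a $T$-scheme $X$ to the set of isomorphism classes of $G$-torsors on $C_X$ with a section over $C_X\smallsetminus Y_X$. We write $q:Y\ra T$ for the finite projection and put $E_Y:=q_*(\WW^\vee|_Y)\in\DM(T)$.
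\end{defn}

Both $\Gr_Y$ and $E_Y$ depend only on the support of $Y$, and by Beauville--Laszlo gluing $\Gr_Y$ depends only on the formal neighbourhood of $Y$. The group $G|_U$ embeds in some $\GL_n$ with affine quotient. Hence $\Gr_Y$ is the union of an increasing sequence of projective $T$-schemes $f_a:X_a\ra T$; see \cite[\S\S1.2, 1.4, 3.1]{Zhu}. Restricting the section to $Z$ defines a map $\Gr_Y\ra\Bun_{G,Z}$.

On $\Gr_Y$, the class $c$ is supported on $Y$. More precisely, a point of $\Gr_Y(X)$ gives a point in the fibre of $\VV(U_X)\ra\VV(U_X\smallsetminus Y_X)$. This is a morphism $i_*\QQ\ra\VV$ on $U_X$, where $i:Y_X\ra U_X$ is the inclusion. Equivalently, it is a morphism $i_*i^*\WW^\vee\ra\QQ\{1\}=\mathrm{pr}_X^!\QQ$. By adjunction we get
\[ \tau:E_Y|_X\ra\QQ_X. \]

\begin{rmk}\label{rmk tau}
The construction has the following properties.
\begin{enumerate}[label={\upshape(\roman*)}]
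\item It is natural in $X$ and $T$. For $Y\subset Y'$, it is compatible with $\Gr_Y\ra\Gr_{Y'}$ and the restriction $E_{Y'}\ra E_Y$.
\item By excision, it can be computed on an \'etale neighbourhood of $Y$, and it is additive for disjoint unions of divisors.
\item Let $\rho:\pi_T^*N^\vee\ra E_Y$ be the restriction from $U_T$ to $Y$. Then $\tau\circ\rho$ is the transpose of the point of $N(X)$ given by $\theta$. Indeed, by \eqref{eq fib} the latter is the image of our class with support in $Y$ under $q_*i^!\VV\ra\mathrm{pr}_{X!}\VV$, and this map is the transpose of $\rho$.
\end{enumerate}
\end{rmk}

The construction also makes sense for the constant group $G_0$ on $\PP^1_\ZZ$ with $Y$ the zero section. It gives the affine Grassmannian $\Gr_0$ and a class $\tau$ on it with values in $W:=\bigoplus_dV_d\{d-1\}$. The next lemma is a restatement of the classical computation of the rational cohomology of a loop group.

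\begin{lemma}\label{lem Bott}
The map $\exp(\tau):M(\Gr_{0,k})\ra\Sym^*W$ is an isomorphism.
\end{lemma}
\begin{proof}
The Schubert schemes $f:X\ra\Spec\ZZ$ in $\Gr_0$ are projective and paved by affine spaces \cite{Fal}. As $K_{-1}(\ZZ)=0$, the localisation triangles split, and $f_*\QQ$ has one summand $\QQ\{-n\}$ for each cell of dimension $n$. This decomposition is preserved by base change. Thus $M(\Gr_{0,k})$ is a sum of motives $\QQ\{n\}$, each with finite multiplicity. Moreover, the ring $\bigoplus_nH^{2n}(\Gr_0,\QQ(n))$ is the same over $\ZZ$, over $k$ and over $\CC$, where it equals the Betti cohomology. So it suffices to show that the components of $\tau$ freely generate $H^*(\Gr_0(\CC),\QQ)$.

Let $G_c\subset G_0(\CC)$ be a maximal compact subgroup. There is a homotopy equivalence $\Gr_0(\CC)\simeq\Omega G_c=\Omega^2BG_c$ \cite[Chapter 8]{PS}, under which the universal torsor on $\Gr_0\times\PP^1$ is classified by the evaluation map. The components of $\tau$ are therefore the double suspensions of the components of $c$. The latter identify $BG_c$ rationally with $\prod_dK(V_d,2d)$. Hence $\tau$ identifies the simply connected space $\Omega^2BG_c$ rationally with $\prod_dK(V_d,2d-2)$.
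\end{proof}

\subsection{The motive of the Grassmannian of a divisor}

Let $Y^r$ be the $r$th fibre power of $Y$ over $T$. It has a natural map to $U^r$.

\begin{thm}\label{thm Gr}
There is an isomorphism
\[ M(\Gr_Y)\simeq\bigoplus_{r\geq0}M(Y^r;\WW^{\boxtimes r})^{\fS_r}, \]
compatible with the maps induced by base change in $T$ and by enlarging $Y$. Its composite with the pushforward to $\bigoplus_rM(U^r;\WW^{\boxtimes r})^{\fS_r}=\Sym^*N$ is the restriction of $\exp(\theta)$ to $\Gr_Y$.
\end{thm}
\begin{proof}
The class $\tau$ gives compatible algebra maps $\Sym^*E_Y\ra f_{a*}\QQ$. Applying $\DD$, we obtain the first of the following two morphisms in $\DM(T)$:
\[ \colim_a f_{a*}\omega_{X_a}\xrightarrow{\ \alpha\ }\prod_r\DD(\Sym^rE_Y)\xleftarrow{\ \beta\ }\bigoplus_r\DD(\Sym^rE_Y). \]
We show that both are isomorphisms.

For $g:T'\ra T$, the algebra maps commute with $g^*$ by proper base change. We have $g^!\DD=\DD g^*$, and $g^!$ preserves limits and colimits. Hence $g^!\alpha$ and $g^!\beta$ are the corresponding maps for $Y_{T'}$. The functors $g^!$ for the strata of a finite stratification are jointly conservative, and $g^!$ is conservative if $g$ is surjective and either \'etale or finite radicial. By noetherian induction, we may therefore assume that the support of $Y$ is the disjoint union of the graphs of maps $y_1,\dots,y_m:T\ra U$. We may also assume that each $y_i$ lifts to an \'etale $U$-scheme which splits $G$ and has an \'etale map to $\AA^1$.

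These choices, followed by translation in $\AA^1$, identify $\Gr_Y$ with $T\times\Gr_0^m$ and $E_Y$ with $\pi_T^*(W^\vee)^{\oplus m}$. By Remark \ref{rmk tau}(ii), and because $c$ is pulled back from $BG_0$ wherever $G$ is split, $\tau$ is pulled back from $\Gr_0^m$. Thus $\alpha$ and $\beta$ are obtained by applying $\pi_T^!$ to
\[ M(\Gr_0)^{\otimes m}\longrightarrow\prod_r\Sym^r(W^{\oplus m})\longleftarrow\Sym^*(W^{\oplus m})=(\Sym^*W)^{\otimes m}. \]
The second map is an isomorphism by \ref{M4}, as the twists in $W$ are positive. The first is then $\exp(\tau)^{\otimes m}$, which is an isomorphism by Lemma \ref{lem Bott}.

Returning to a general $T$, let $q_r:Y^r\ra T$ be the projection. Then $\DD(E_Y^{\otimes r})=q_{r*}(\omega_{Y^r}\otimes\WW^{\boxtimes r})$, so $\pi_{T!}(\beta^{-1}\alpha)$ is the required isomorphism. Its naturality follows from Remark \ref{rmk tau}(i). Finally, the pushforward along $Y^r\ra U^r$ is the composite
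\[ \pi_{T!}\DD(E_Y^{\otimes r})\xrightarrow{\DD(\rho^{\otimes r})}\pi_{T!}\pi_T^!N^{\otimes r}\longrightarrow N^{\otimes r}. \]
The resulting map $M(\Gr_Y)\ra N^{\otimes r}$ is therefore the transpose of $(\tau\circ\rho)^{\otimes r}$. By Remark \ref{rmk tau}(iii), this is the $r$th component of $\exp(\theta)$.
\end{proof}

\section{The formula for the motive of the stack of bundles}\label{sec formula}

\subsection{An inductive system of Grassmannians}\label{sec system}

We keep the assumptions of \S\ref{sec Gr} and work with presheaves on affine $k$-schemes of finite type. Let $F=k(C)$, with completions $F_x$. We use the theorem of Steinberg and Borel--Springer that torsors under a connected reductive group over a $C_1$ field are trivial \cite[III.2.3]{Ser}. It implies that $G_F$ is quasi-split. As $G_F$ is simply connected, the maximal torus of a Borel subgroup is induced. The big cell of $G_F$ is therefore isomorphic to an open subset of an affine space over $F$.

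Let $\cR(T)$ be the set of isomorphism classes of pairs $(\cP,\sigma)$, where $\cP$ is a $G$-torsor on $C_T$ and $\sigma$ is the germ of a section on a Zariski neighbourhood of $Z_T$. Such a neighbourhood meets every fibre over $T$, so it is schematically dense. Hence the pairs have no automorphisms, and a germ extends in at most one way to any given neighbourhood. Restricting $\sigma$ to $Z_T$ defines $\cR\ra\Bun_{G,Z}$. The \v Cech nerve of this map is $\cR\times\cK_Z^\bullet$, where $\cK_Z(T)$ is the group of germs of sections of $G$ along $Z_T$ which restrict to $1$ on $Z_T$.

The next lemma is a variant of the uniformisation arguments in \cite{DS,Hei}.

\begin{lemma}\label{lem sections}
The map $\cR\ra\Bun_{G,Z}$ has sections \'etale-locally.
\end{lemma}
\begin{proof}
Let $\cP\in\Bun_{G,Z}(k)$. It suffices to find a smooth chart through $\cP$ which lifts to $\cR$. The torsor $\cP_F$ is trivial, and $G_F$ satisfies weak approximation because it is rational. For $z\in Z$, the sections over $\widehat\cO_z$ which extend the level structure form a non-empty open subset of $\cP(F_z)$. Hence there is a germ $\sigma$ extending the level structure.

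Choose $x\in U(k)$ in the domain of $\sigma$, and identify $G$ with $G_0$ over $\widehat\cO_x$. As $C\smallsetminus\{x\}$ is affine, the boundary map
\[ \partial:\mathrm{Lie}(G_0)\otimes F_x\ra H^1(C,\ad(\cP)(-Z)) \]
is surjective. The Lie algebra of $G_{0,k}$ is spanned by the conjugates of root vectors. Indeed, their span contains the derivatives of the coroots by a computation in $\mathrm{SL}_2$, and these span the Lie algebra of the maximal torus because $G_0$ is simply connected. So there are homomorphisms $u_1,\dots,u_n:\GG_a\ra G_{0,k}$ and elements $f_i\in F_x$ such that the classes $\partial(du_i(1)\otimes f_i)$ span the target.

Glue the constant family $\cP|_{C\smallsetminus\{x\}}$ to the trivial torsor on the formal disc at $x$ along the section $\sigma\cdot\prod_iu_i(a_if_i)$, for $a\in\AA^n$. The germ of $\sigma$ along $Z$ is unaffected, so we get a map $\AA^n\ra\cR$. Its composite to the smooth stack $\Bun_{G,Z}$ sends $0$ to $\cP$ and has surjective Kodaira--Spencer map at $0$. It is therefore smooth near $0$.
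\end{proof}

\begin{lemma}\label{lem contract}
For $m\gg0$, the presheaf $\cK_{mZ}$ is $\AA^1$-contractible.
\end{lemma}
\begin{proof}
Let $O$ be the semilocal ring of $C$ along $Z$, and let $t\in O$ generate the ideal of $Z$. Write $G_O=\Spec A$, let $I\subset A$ be the augmentation ideal, and choose generators $a_1,\dots,a_n\in I$ of the $O$-algebra $A$. For a $k$-algebra $\Lambda$ of finite type, let $\Lambda'$ be the localisation of $\Lambda\otimes_kO$ at the elements congruent to $1$ modulo $t$. This is the ring of germs of functions along $Z_\Lambda$, and $t$ is a non-zero-divisor in its Jacobson radical. We have
\[ \cK_{mZ}(\Lambda)=\{g\in\Hom_{O\text{-alg}}(A,\Lambda'):g(I)\subset t^m\Lambda'\}. \]

Let $\phi$ be an open immersion of the big cell of $G_F$ into an affine space, with $\phi(1)=0$. The rational map $\gamma(s,g)=\phi^{-1}(s\phi(g))$ from $\AA^1\times G_F$ to $G_F$ is defined near $\AA^1\times\{1\}$. So it is defined on a principal open subset $\{1+e\neq0\}$ with $e\in I_F[s]$. We have $\gamma(s,1)=1$, and the differential of $\gamma(s,-)$ at $1$ is multiplication by $s$. After replacing $1+e$ by a power, we can thus write
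\[ \gamma^*a_i=\frac{sa_i+b_i}{1+e}\qquad\text{with }b_i\in I_F^2[s]. \]
Choose $\nu\geq0$ with $t^\nu e\in I[s]$ and $t^\nu b_i\in I^2[s]$ for all $i$, and let $m>\nu$. For $g\in\cK_{mZ}(\Lambda)$, the element $g(e)$ is divisible by $t^{m-\nu}$, so $1+g(e)$ is a unit in $\Lambda[s]'$. Also $g(b_i)$ is divisible by $t^{2m-\nu}$, and hence by $t^m$. It follows that $\gamma(s,g)\in\cK_{mZ}(\Lambda[s])$. This is natural in $\Lambda$, with $\gamma(0,g)=1$ and $\gamma(1,g)=g$.
\end{proof}

Fix $x_0\in U(k)$ and consider the affine spaces
\[ \Sigma_n:=\{f\in H^0(C,\cO(nx_0)):f|_Z=1\}. \]
Multiplication makes the presheaf $\Sigma=\coprod_{n\geq0}\Sigma_n$ a commutative monoid. It is cancellative, since a section which is non-zero on every fibre is a non-zero-divisor. The element $1\in\Sigma_1$ generates a submonoid $\NN$, which acts by the inclusions $\Sigma_n\subset\Sigma_{n+1}$. Let $Y_n\subset U\times\Sigma_n$ be the zero divisor of the universal section of $\cO(nx_0)$. For $T$ affine, Serre vanishing shows that
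\begin{equation}\label{eq Serre}
\text{every closed subscheme of $C_T$ disjoint from $Z_T$ lies in the divisor of some $f\in\Sigma(T)$.}
\end{equation}

\begin{lemma}\label{lem telescope}
Let $X$ be a presheaf of sets. Let $X_n\subset X\times\Sigma_n$ be subpresheaves such that $X_\bullet=\coprod_nX_n$ is stable under $\Sigma$ and $X_\bullet(T)\ra X(T)$ is surjective for all $T$. Then $\colim_nM(X_n)\ra M(X)$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $X_\bullet/\!\!/\Sigma$ be the colimit of the bar construction $[m]\mapsto X_\bullet\times\Sigma^m$. The fibre of $(X_\bullet/\!\!/\Sigma)(T)\ra X(T)$ over $x$ is the nerve of the set $\{f:(x,f)\in X_\bullet(T)\}$ ordered by divisibility. This set is non-empty, and it is directed because it contains $ff'$ whenever it contains $f$ and $f'$. So its nerve is contractible, and $X_\bullet/\!\!/\Sigma\simeq X$.

The inclusion $\NN\ra\Sigma$ induces an isomorphism of motives, as each $\Sigma_n$ is an affine space. Comparing the bar constructions term by term gives $M(X_\bullet/\!\!/\NN)\simeq M(X_\bullet/\!\!/\Sigma)$. Finally, $X_\bullet/\!\!/\NN$ is the homotopy colimit of $X_0\ra X_1\ra\cdots$.
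\end{proof}

\begin{prop}\label{prop smooth}
Under the assumptions of \S\ref{sec Gr}, the tautological map is an isomorphism.
\end{prop}
\begin{proof}
By Corollary \ref{cor change level} we may replace $Z$ by a multiple, and so assume that $M(\cK_Z)=\QQ$ by Lemma \ref{lem contract}. Lemma \ref{lem sections} and \'etale descent then give
\[ M(\Bun_{G,Z})\simeq\colim_{[m]}M(\cR\times\cK_Z^m)\simeq M(\cR). \]
By \eqref{eq Serre}, Lemma \ref{lem telescope} applies to $\Gr_{Y_n}\subset\cR\times\Sigma_n$. It also applies to $(Y_n\times_U\widetilde U)^r\subset\widetilde U^r\times\Sigma_n$, equivariantly for $\Gamma^r\rtimes\fS_r$. In the second case we tensor with $W^{\otimes r}$ and take $\Gamma^r$-invariants. This gives
\[ \colim_nM(\Gr_{Y_n})\simeq M(\Bun_{G,Z}),\qquad\colim_nM(Y_n^r;\WW^{\boxtimes r})\simeq N^{\otimes r}. \]
The transition maps come from enlarging $Y_n$ to $Y_{n+1}|_{\Sigma_n}=Y_n+x_0$ and from the inclusion $\Sigma_n\subset\Sigma_{n+1}$. So Theorem \ref{thm Gr} provides commutative squares
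\[ \xymatrix{
M(\Gr_{Y_n})\ar[r]^-{\sim}\ar[d]&\bigoplus_rM(Y_n^r;\WW^{\boxtimes r})^{\fS_r}\ar[d]\\
M(\Bun_{G,Z})\ar[r]^-{\exp(\theta)}&\Sym^*N
} \]
which are compatible with the transition maps in the homotopy category. Apply $\Hom(P,-)$ with $P$ compact and take the colimit over $n$. Both vertical maps become bijective, so $\Hom(P,\exp(\theta))$ is bijective. We conclude by \ref{M1}.
\end{proof}

\subsection{A proof of the formula for simply connected groups}

\begin{proof}[Proof of Theorem \ref{thm level}]
We show that $\exp(\theta)$ is an isomorphism. It commutes with base change, so by \ref{M2} we may assume that $S=\Spec k$ with $k$ algebraically closed.

We first reduce to the case where $C$ is reduced. By induction, it suffices to compare $C$ with a closed subscheme $C_0$ defined by a square-zero ideal $J$. The motive $N$ is the same for both, so we must show that restriction to $(C_0,Z\cap C_0)$ induces an isomorphism on the motives of the two stacks. Let $T$ be smooth and affine, and let $\cP_0$ be a torsor on $C_{0,T}$ trivialised along $(Z\cap C_0)_T$. Gluing with the trivial torsor on $Z_T$ extends it uniquely, with its level structure, to $(C_0\cup Z)_T$. This subscheme is defined by the square-zero ideal $J'=J\cap I_Z$. The obstruction to extending further to $C_T$ lies in $H^2(C_T,\ad(\cP_0)\otimes J')=0$. A choice of extension identifies the fibre of the restriction map over $T$ with the stack of torsors under the coherent sheaf $\ad(\cP_0)\otimes J'$. Scalar multiplication contracts this stack onto $T$. Taking the colimit over all such $T$ gives the claim.

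Now let $C$ be reduced, with normalisation $\nu:C'\ra C$ and conductor ideal $\mathfrak c$. By Corollary \ref{cor change level}, we may first enlarge $Z$ so that it meets every irreducible component, and then replace $I_Z$ by $I_Z\mathfrak c$. Now $I_Z$ is an ideal of $\nu_*\cO_{C'}$. It defines a subscheme $Z'\subset C'$ with
\[ C=C'\amalg_{Z'}Z\qquad\text{and}\qquad C'\smallsetminus Z'=U. \]
By Milnor patching for flat modules, and hence for $G$-torsors \cite[Th\'eor\`eme 2.2]{Fer}, pullback identifies $\Bun_{G,Z}$ with $\Bun_{\nu^*G,Z'}$. This is compatible with $\theta$, so we may assume that $C$ is normal.

The tautological map is then the tensor product of those of the connected components of $C$. A zero-dimensional component lies in $Z$ and contributes the identity of $\QQ$. The other components are covered by Proposition \ref{prop smooth}.
\end{proof}

\subsection{A proof of the formula for reductive groups}\label{sec reductive}

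\begin{lemma}\label{lem lift}
Let $1\ra G'\ra G\ra G''\ra1$ be an exact sequence of reductive group schemes over a family of curves. Then $\Bun_G\ra\Bun_{G''}$ is smooth and surjective.
\end{lemma}
\begin{proof}
The obstructions to smoothness lie in a coherent $H^2$, which vanishes. For surjectivity, we work over an algebraically closed field. By smoothness and the theorem of Steinberg and Borel--Springer, torsors under a reductive group are trivial over any Artinian ring whose residue fields are $C_1$. So a $G''$-torsor is trivial outside a finite set of closed points $x$. It is also trivial over each henselisation $\cO_x^h$. It is therefore glued from trivial torsors by elements of $G''(A_x)$, where $\Spec A_x$ is the punctured spectrum of $\cO_x^h$. The ring $A_x$ is Artinian with $C_1$ residue fields. Thus $H^1(A_x,G')$ is trivial, and the gluing data lift to $G$.
\end{proof}

Let $G$ be reductive over $C$, with radical $G^{\mathrm{rad}}$, and let $G^{\mathrm{sc}}$ be the simply connected cover of $G^{\mathrm{der}}$. Let $\mu$ be the kernel of $G^{\mathrm{sc}}\times G^{\mathrm{rad}}\ra G$. Let $Q$ be the twist of the maximal torus of $G_0$ by the $\Gamma$-torsor $\varpi$. It contains the centre of $G^{\mathrm{sc}}$, so there is a homomorphism $\mu\ra Q$. The quotient
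\[ \widetilde G:=(G^{\mathrm{sc}}\times G^{\mathrm{rad}}\times Q)/\mu \]
by the diagonally embedded $\mu$ is a central extension of $G$ by $Q$, with derived group $G^{\mathrm{sc}}$. Let $D$ be the torus $\widetilde G/G^{\mathrm{sc}}$. We define
\[ \Bun_G^{\ab}:=[\Bun_D/\Bun_Q], \]
the quotient being taken in \'etale sheaves of spaces. By Lemma \ref{lem lift}, we have $\Bun_G=[\Bun_{\widetilde G}/\Bun_Q]$. Hence there is a map $\Bun_G\ra\Bun_G^{\ab}$ whose base change to $\Bun_D$ is $\Bun_{\widetilde G}\ra\Bun_D$. If $G^{\mathrm{der}}$ is simply connected, then $D$ is an extension of $G/G^{\mathrm{der}}$ by $Q$, and the lemma gives $\Bun_G^{\ab}=\Bun_{G/G^{\mathrm{der}}}$.

\begin{proof}[Proof of Theorem \ref{main thm}]
Take $Z=\emptyset$, so that $N=p_*\VV_G$. The diagonal of $\Bun_G$, the map to $\Bun_G^{\ab}$ and $\exp(\theta)$ define
\[ M_S(\Bun_G)\ra M_S(\Bun_G^{\ab})\otimes\Sym^*N. \]
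To check that this is an isomorphism, we may assume that $S$ and $C$ are schemes. For any sheaf $T$ over $\Bun_G^{\ab}$, put $X_T=\Bun_G\times_{\Bun_G^{\ab}}T$. The same formula gives a natural map $M_S(X_T)\ra M_S(T)\otimes\Sym^*N$, and both sides preserve colimits in $T$. We may therefore assume that $T$ is a smooth $S$-scheme whose map to $\Bun_G^{\ab}$ lifts to $\Bun_D$.

In this case $X_T=\Bun_{\widetilde G}\times_{\Bun_D}T$ is a smooth stack over $T$. Our map is the image of
\[ \exp(\theta|_{X_T}):M_T(X_T)\ra\Sym^*N|_T \]
under the left adjoint of the pullback $\DM(S)\ra\DM(T)$. By \ref{M2}, it suffices to treat the fibre over a geometric point $t$ of $T$.

By Lemma \ref{lem lift}, there is a point $\cP$ of $X_t$. Twisting by $\cP$ identifies $X_t$ with $\Bun_{G'}$, where $G'={}^{\cP}G^{\mathrm{sc}}$ is simply connected over $C_t$. It also identifies the two maps from $X_t\times C_t$ to $B\Aut(G_0)$. So $\theta|_{X_t}$ differs from the class $\theta$ of $G'$ by a constant in $\Hom(\QQ,N_t)$, which comes from the change of base point. This group vanishes by Lemma \ref{lem vanishing}(i), since $d\geq2>\dim C_t$ for all the degrees $d$. We conclude by Theorem \ref{thm level} for $G'$ and $Z=\emptyset$.
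\end{proof}

\begin{proof}[Proof of Corollary \ref{cor vb}]
The first formula is the case $G=\GL_n$ of Theorem \ref{main thm}. By construction it respects any decomposition of $\Pic$ into open and closed substacks. If $C$ is smooth over a field $k$, then $p_*\QQ\{i+1\}=M(C)\{i\}$, whose symmetric algebra is $Z(C,\QQ\{i\})$.

It remains to identify $M(\Pic^d)$. Choose a closed point $x\in C$, of degree $e$, and consider
\[ \Pic^d\ra\Jac(C)\times B\GG_m,\qquad L\mapsto\bigl(L^{\otimes e}(-dx),\ \mathrm{Nm}_{k(x)/k}(L|_x)\bigr). \]
Over $\bar k$ we have $\Pic^d\simeq\Jac(C)\times B\GG_m$, and this map becomes multiplication by $e$ on both factors, followed by an automorphism. Multiplication by $e$ acts by powers of $e$ on the K\"unneth summands of $M(\Jac(C))$ (see \cite{AHPL}) and of $M(B\GG_m)$. By \ref{M2}, the map induces an isomorphism of motives over $k$.
\end{proof}

\subsection{Groups with bad reduction}

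We now remove the level structure from Theorem \ref{thm level}. Put $H=\Res_{Z/S}G$, so that $BH(T)=BG(Z_T)$. Take $\cF=j_*\VV$ and consider the fibre sequence $N\ra p_*\cF\ra N''$, where $N''$ is the pushforward of $\cF|_Z$ to $S$. The right arrow of \eqref{eq fib} is a morphism $\QQ\ra N''|_{BH}$ in $\DM(BH)$. Pulling back along it gives an extension
\[ N|_{BH}\longrightarrow\cL\xrightarrow{\ \epsilon\ }\QQ. \]
Applying $\epsilon$ to the last tensor factor defines maps $\Sym^{r+1}\cL\ra\Sym^r\cL$, as in the construction of the logarithm sheaf \cite{HK}.

\begin{prop}\label{prop log}
In the situation of Theorem \ref{thm level}, we have $M_{BH}(\Bun_G)\simeq\lim_r\Sym^r\cL$. Thus $M_S(\Bun_G)$ is the image of this limit under the left adjoint of $\DM(S)\ra\DM(BH)$.
\end{prop}
\begin{proof}
The right square of \eqref{eq fib} gives a map $\lambda:M_{BH}(\Bun_G)\ra\cL$ such that $\epsilon\circ\lambda$ is the counit. The composites of the diagonals with $\lambda^{\otimes r}$ are therefore compatible, and they define a map to $\lim_r\Sym^r\cL$.

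Pullback along the smooth cover $S\ra BH$ is conservative and preserves limits. It turns $\Bun_G$ into $\Bun_{G,Z}$ and $\cL$ into $\QQ\oplus N$, and the second component of $\lambda$ becomes $\theta$. The tower becomes that of the finite products $\prod_{i\leq r}\Sym^iN$. So our map becomes $\exp(\theta)$, which is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm parahoric}]
Give $Z$ its reduced structure, so that $H=\prod_{x\in Z}G_x$ is connected. Write $\varpi:\widetilde C\ra C$ also for the ramified cover, and put $\cF=\bigoplus_d(\varpi_*\QQ\otimes V_d)^\Gamma\{d\}$. Then
\[ p_*\cF=\bigoplus_d(M(\widetilde C)\otimes V_d)^\Gamma\{d-1\},\qquad x^*\cF=\bigoplus_dV_d^{I_x}\{d\}. \]
By the Gysin sequence, the obstructions to extending $c$ from $BG|_{\widetilde U}$ to $BG|_{\widetilde C}$ lie in the groups $H^{2d-1}(BG_x,\QQ(d-1))\otimes V_d$. These vanish by \eqref{eq BH}. After averaging over $\Gamma$, we obtain an extension $\overline M_C(BG)\ra\cF$ of $c$. Its fibre at $x$ induces a map of graded polynomial rings
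\[ R_x:=\Sym^*\bigl((V^{I_x})^\vee\bigr)\ra\CH^*(BG_x). \]
We claim that it makes the target a finite free $R_x$-module.

Let $Q$ be a maximal torus of $G_x$, and let $\tilde x\in\widetilde C$ be a point above $x$ with stabiliser $I_x$. By \cite[Expos\'e XI, \S4]{SGA3}, $Q$ extends to a constant closed subtorus of $G$ over a connected \'etale neighbourhood $C'$ of $\tilde x$ in $\widetilde C$. By the projective bundle formula, a class in $\CH^*(BQ\times C')$ has the same restriction to $\CH^*(BQ)$ at every closed point of $C'$. At a general point, $Q$ is a subtorus of $G_0$, and the components of $c$ restrict to the images of the generators of $R$ under the finite map $R\ra\CH^*(BQ)$. Comparing with the restriction at $\tilde x$, we see that $\CH^*(BQ)$ is finite over $R_x$. Hence so is its subring $\CH^*(BG_x)$.

The $\Gamma$-equivariant quotient map $(X^*_\QQ)^\vee\ra\Spec R=V$ is \'etale at the sum of the positive coroots, which is fixed by $\Gamma$. Thus $V\simeq(X^*_\QQ)^\vee$ as representations of $\Gamma$. Since $G_{F_x}$ is quasi-split, its split rank is $\dim(X^*_\QQ)^{I_x}=\dim V^{I_x}$. By hypothesis this is the rank of $G_x$. The two polynomial rings therefore have the same dimension, and the claim follows because polynomial rings are Cohen--Macaulay. Comparing Hilbert series shows that a homogeneous basis has $b_j$ elements of degree $j$.

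Diagram \eqref{eq fib} now gives a map of $h(BH)$-algebras
\[ A:=\Sym^*\bigl((p_*\cF)^\vee\bigr)\otimes_{\Sym^*(N''^\vee)}h(BH)\longrightarrow h(\Bun_G),\qquad\text{where }N''=\bigoplus_{x\in Z}x^*\cF. \]
The proof of Lemma \ref{lem vanishing}(ii) applies to $p_*\cF$ in place of $N$. Together with the claim, it shows that $A^\vee\simeq\Sym^*(p_*\cF)\otimes\bigotimes_xL_x$ and that this motive is bounded. Moreover, $A\otimes_{h(BH)}\QQ=\Sym^*(N^\vee)$ presents $\Bun_{G,Z}$ by Theorem \ref{thm level}. By Theorem \ref{thm torsor}, the algebra $A$ presents $\Bun_G$, which is the required formula.
\end{proof}

\end{document}
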